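\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Cw}{\dot C_{\frac23(d-s),\frac32}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Reflectionless measures for non-integer $s$]{Reflectionless measures and capacities for the $s$-Riesz transform for every non-integer $s$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s\in(0,d)$ be any non-integer. We show that the $s$-Riesz transform in $\R^d$ has no non-zero reflectionless measure $\mu$ with $\inf_{x\in\supp\mu}\mu(B(x,1))>0$. We deduce that the transform is unbounded in $L^2(\mu)$ as soon as $\mu$ is non-atomic and has positive lower $s$-density along one sequence of radii, however sparse. We also prove the Mateu--Prat--Verdera conjecture on the capacity $\gamma_s$ for all compact sets which are Ahlfors regular with respect to some gauge function. There is no restriction on the codimension.
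\end{abstract}
\maketitle

\section{Introduction and Background}

Let $0<s<d$ and $K(x)=x/|x|^{s+1}$ for $x\in\R^d\setminus\{0\}$. All measures below are positive Radon measures and all balls are closed. Put
$$R^s_{\mu,\ve}f(x)=\int_{|y-x|>\ve}K(y-x)f(y)\,d\mu(y),\qquad
\|R^s_\mu\|=\sup_{\ve>0}\|R^s_{\mu,\ve}\|_{L^2(\mu)\to L^2(\mu)}.$$
The $s$-Riesz transform $R^s_\mu$ is called bounded if this norm is finite. We write $\theta_\mu(x,r)=\mu(B(x,r))/r^s$, and we say that $\mu$ has $s$-growth if $\theta_\mu$ is bounded. A measure without point masses satisfies $\theta_\mu\le C\|R^s_\mu\|$ \cite[p.~56]{David}.

Three related conjectures describe what is expected when $s$ is not an integer. The first one is qualitative:
\begin{equation}\label{conjA}
\mbox{if $\mu$ has no point masses and $R^s_\mu$ is bounded, then }\lim_{r\to0}\theta_\mu(x,r)=0\ \ \mu\mbox{-a.e.}
\end{equation}
The second one, due to Mateu, Prat and Verdera \cite{MPV}, is its sharp quantitative form. For a compact set $E$, let $\gamma_s(E)$ be the supremum of $|\langle T,1\rangle|$ over the distributions $T$ supported on $E$ with $\|K*T\|_\infty\le1$. The conjecture is that
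\begin{equation}\label{conjB}
\gamma_s(E)\approx\Cw(E).
\end{equation}
The right side is a capacity of non-linear potential theory. By Wolff's theorem \cite[Chapter 4]{AH},
\begin{equation}\label{wolff}
\Cw(E)\approx\sup\Big\{\mu(E):\ \supp\mu\subset E,\ \int_0^\infty\theta_\mu(x,r)^2\,\frac{dr}r\le1\mbox{ on }E\Big\}.
\end{equation}
The third one was raised as a question by Jaye and Nazarov \cite{JN2}. A measure $\mu$ with $s$-growth is \emph{reflectionless} if $\langle R^s\mu,\psi\rangle_\mu=0$ for every compactly supported Lipschitz function $\psi$ with $\int\psi\,d\mu=0$. The pairing is recalled in Section \ref{secprel}; as in \cite{JN2}, we do not require $R^s_\mu$ to be bounded. The question is whether every reflectionless measure is zero.

For $0<s<1$ the three statements were proved, respectively, by Prat \cite{Prat1}, by Mateu, Prat and Verdera \cite{MPV}, and by Prat and Tolsa \cite{PT}, whose paper is our starting point. These proofs rest on the positivity of the symmetrized kernel, which is lost for $s>1$. For $d-1<s<d$ they were proved in \cite{ENV2}, \cite{JNRT} and \cite{JN2}, using a maximum principle which is only available in codimension at most one.

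For $1<s<d-1$ the literature contains much less. Vihtil\"a \cite{Vi} showed that \eqref{conjA} holds with $\liminf$ in place of $\lim$. Eiderman, Nazarov and Volberg \cite{ENV1} proved that
\begin{equation}\label{easy}
\gamma_s(E)\gtrsim\Cw(E)\qquad\mbox{for all compact $E$ and all $0<s<d$.}
\end{equation}
The converse was obtained for corner Cantor sets by Tolsa \cite{To}, after work of Mateu and Tolsa \cite{MT}; see also Eiderman and Volberg \cite{EV}. Bilipschitz images of these sets were treated in \cite{GPT} when the densities of the successive generations decrease. The extension to uniformly disconnected sets by Reguera and Tolsa \cite{RT} needs $s>d-1$. As for non-zero reflectionless measures, it is shown in \cite{JN2} that they have nowhere dense support and infinite $(s-1)$-energy. The recent preprint \cite{OAI} on the David--Semmes problem covers all codimensions, but concerns Ahlfors regular measures of integer dimension.

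Our main result is valid for all non-integer $s$ and all $d$.

\begin{theorem}\label{th1}
Let $s\in(0,d)\setminus\Z$. There is no non-zero reflectionless measure $\mu$ for the $s$-Riesz transform such that
\begin{equation}\label{massive}
\inf_{x\in\supp\mu}\mu(B(x,1))>0.
\end{equation}
\end{theorem}

Condition \eqref{massive} involves a single scale, and it holds automatically on bounded parts of the support. It only forbids the measure to fade away at infinity. Because no other scale is involved, the theorem applies to blow-ups of measures with zero lower density.

\begin{theorem}\label{th2}
Let $s\in(0,d)\setminus\Z$, and let $\mu$ be a measure without point masses such that $R^s_\mu$ is bounded. Then, for every sequence of radii $r_j\to0$,
$$\liminf_{j\to\infty}\frac{\mu(B(x,r_j))}{r_j^s}=0\qquad\mbox{for $\mu$-a.e.\ $x$.}$$
\end{theorem}

Vihtil\"a's theorem excludes a lower density bound at all small radii. Theorem \ref{th2} excludes it along any given sequence. The conjecture \eqref{conjA} is the same statement with a sequence that may depend on $x$.

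We call a compact set $E$ \emph{homogeneous}, with constant $A$, if it is the support of a probability measure $\sigma$ such that
$$\sigma(B(x,r))\le A\,\sigma(B(y,r))\qquad\mbox{for all $x,y\in E$ and $r>0$.}$$
In other words, $\sigma(B(x,r))\approx h(r)$ on $E$, where $h(r)=\sup_{x\in E}\sigma(B(x,r))$. Nothing is assumed about the gauge $h$ or about the shape of $E$.

\begin{theorem}\label{th3}
Let $s\in(0,d)\setminus\Z$. Every homogeneous compact set $E\subset\R^d$ satisfies
$$\gamma_s(E)\approx\Cw(E)\approx\bigg(\int_0^\infty\Big(\frac{h(r)}{r^s}\Big)^2\,\frac{dr}r\bigg)^{-1/2},$$
with constants depending only on $s$, $d$ and $A$. In particular, $\gamma_s(E)=0$ if and only if the integral diverges.
\end{theorem}

The homogeneous sets include the Cantor sets of \cite{To}, the Ahlfors regular sets of any dimension, and connected sets such as carpets whose ratios vary from one generation to the next. The class is closed under products and bilipschitz maps.

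The three conjectures are not settled here in full generality. In Section \ref{secother} we show that removing \eqref{massive} requires an argument of a different kind. Our proof of Theorem \ref{th1} works for every kernel $x\,k(x)$ with $k$ smooth, even, positive and homogeneous, and we construct a kernel of this type which has a non-zero reflectionless measure.

To prove Theorem \ref{th1} we touch the support with an empty ball and lower the ambient dimension. This is the scheme of \cite{Vi}, and it is related to the use of corners in \cite{To}. What is new is an estimate at the touching point which needs no lower density and which becomes small with the density at the scale of the ball, together with a way of finding large balls of this kind. We also use the compactness and almost orthogonality methods of \cite{JN1,JN2}. For Theorem \ref{th3} we add a martingale argument which compares an arbitrary measure on $E$ with $\sigma$.

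\section{Preliminary results}\label{secprel}

Write $K(x)=x\,k(x)$ with $k(x)=|x|^{-s-1}$. For $t>0$ set $k_t=\min(k,t^{-s-1})$ and $K_t(x)=x\,k_t(x)$. Then $K_t(x)=K(x)$ for $|x|\ge t$, and
\begin{equation}\label{kt}
k_t(x)\approx(t+|x|)^{-s-1},\qquad|\nabla k_t(x)|\lesssim(t+|x|)^{-s-2}.
\end{equation}
We use the smoothed density
$$\PP_\mu(x,t)=\int\frac{t\,d\mu(y)}{(t+|y-x|)^{s+1}}\approx t\int_t^\infty\theta_\mu(x,r)\,\frac{dr}{r^2}\gtrsim\theta_\mu(x,t).$$
If $\theta_\mu\le1$, then $\PP_\mu\lesssim1$ and
\begin{equation}\label{near}
\int_{B(x,r)}|y-x|^{1-s}\,d\mu(y)\lesssim r.
\end{equation}

Let $\mu$ have $s$-growth and let $\psi$ be Lipschitz with compact support. Define
\begin{equation}\label{pairing}
\begin{split}
\Lambda_\mu(\psi)={}&\iint\psi(x)\big(K_t(y-x)-K_1(y)\big)\,d\mu(y)\,d\mu(x)\\
&+\frac12\iint(K-K_t)(y-x)\big(\psi(x)-\psi(y)\big)\,d\mu(y)\,d\mu(x).
\end{split}
\end{equation}
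Both integrals converge absolutely, and by antisymmetry their sum does not depend on $t$. If $\int\psi\,d\mu=0$, the term $K_1(y)$ disappears on integrating first in $x$, and $\Lambda_\mu(\psi)$ is by definition $\langle R^s\mu,\psi\rangle_\mu$. Following \cite{JN2}, we consider the oscillation
$$\OO_\mu(x,r)=\sup\Big\{|\Lambda_\mu(\psi)|:\ \supp\psi\subset B(x,r),\ \Lip\psi\le\frac1r,\ \int\psi\,d\mu=0\Big\}.$$
It is upper semicontinuous in $x$, by the Arzel\`a--Ascoli theorem, and it vanishes identically exactly when $\mu$ is reflectionless. We have
\begin{equation}\label{mono}
\OO_\mu(x,r)\le\frac{r'}r\,\OO_\mu(x',r')\qquad\mbox{if }B(x,r)\subset B(x',r'),
\end{equation}
\begin{equation}\label{scale}
\OO_{\widetilde\mu}(0,L)=\frac{\ell^s}{b^2}\,\OO_\mu(x,L\ell)\qquad\mbox{if }\widetilde\mu=b^{-1}\mu(x+\ell\,\cdot\,).
\end{equation}

The next two lemmas are versions of results in \cite{JN1,JN2}. We include the short proofs.

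\begin{lemma}\label{lemcomp}
Let $\mu_n$ and $\nu\ne0$ have $s$-growth, and let $\mu_n\to\nu$ weakly. Suppose that for every $L>0$ we have $\OO_{\mu_n}(0,L)\to0$ and
\begin{equation}\label{tight1}
\lim_{t\to0}\limsup_{n\to\infty}\int_{B(0,L)}\int_{B(x,t)}|y-x|^{1-s}\,d\mu_n(y)\,d\mu_n(x)=0.
\end{equation}
Suppose also that
\begin{equation}\label{tight2}
\lim_{L\to\infty}\limsup_{n\to\infty}\int_{|y|>L}|y|^{-s-1}\,d\mu_n(y)=0.
\end{equation}
Then $\nu$ is reflectionless. Conditions \eqref{tight1} and \eqref{tight2} hold if the functions $\theta_{\mu_n}$ are uniformly bounded.
\end{lemma}

\begin{proof}
For fixed $t$, the first integrand in \eqref{pairing} is continuous, compactly supported in $x$, and $O((1+|y|)^{-s-1})$. So the first integral passes to the limit by \eqref{tight2}. The second one is controlled for small $t$ by \eqref{tight1}. Hence $\Lambda_{\mu_n}(\psi)\to\Lambda_\nu(\psi)$ for every $\psi$.

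Let $\int\psi\,d\nu=0$, and fix a compactly supported Lipschitz function $\varphi$ with $\int\varphi\,d\nu=1$. For large $n$ there are numbers $a_n\to0$ such that $\psi-a_n\varphi$ has $\mu_n$-mean zero. Then $\Lambda_\nu(\psi)=\lim\Lambda_{\mu_n}(\psi-a_n\varphi)=0$. The last assertion follows by splitting into dyadic annuli.
\end{proof}

\begin{lemma}\label{lembessel}
Let $\mu$ be a finite measure with $s$-growth, and let $(r_j)$ be a sequence of radii, indexed by an interval of $\Z$, with $r_{j+1}\le r_j/2$. Then
$$\sum_j\int\bigg(\frac{\OO_\mu(x,r_j)}{\mu(B(x,7r_j))}\bigg)^2d\mu(x)\lesssim\|R^s_\mu\|^2\,\mu(\R^d).$$
\end{lemma}

\begin{proof}
We may assume that $R^s_\mu$ is bounded. Let $F$ be a weak limit point in $L^2(\mu)$ of $R^s_{\mu,\ve}1$ as $\ve\to0$. By antisymmetry, $\Lambda_\mu(\psi)=\int F\psi\,d\mu$ when $\psi$ has mean zero.

For each $j$ take a maximal $r_j$-separated subset of $\supp\mu$, and consider the balls $B=B(z,2r_j)$ centered at its points. For each such ball let $\psi_B$ be any function admitted in the definition of $\OO_\mu(z,2r_j)$. Note that $|\psi_B|\le1$. If $r(B')\le r(B)$, the zero mean of $\psi_{B'}$ gives
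$$\Big|\int\psi_B\psi_{B'}\,d\mu\Big|\le\frac{r(B')}{r(B)}\,\mu(B'),$$
and the integral vanishes unless $B'\subset3B$. The balls $3B$ of a given generation have bounded overlap. Therefore, for finitely many real coefficients $a_B$,
$$\Big\|\sum_Ba_B\psi_B\Big\|_{L^2(\mu)}^2\le\sum_{\substack{r(B')\le r(B)\\ B'\subset3B}}(a_B^2+a_{B'}^2)\frac{r(B')}{r(B)}\,\mu(B')\lesssim\sum_Ba_B^2\,\mu(3B).$$
By duality, $\sum_B\OO_\mu(z,2r_j)^2/\mu(3B)\lesssim\|F\|^2_{L^2(\mu)}$. Finally, the balls $B(z,r_j)$ cover $\supp\mu$, and for $x\in B(z,r_j)$ we have $\OO_\mu(x,r_j)\le2\,\OO_\mu(z,2r_j)$ and $3B\subset B(x,7r_j)$.
\end{proof}

\section{The main Lemma}

In this section $s\in(0,d)$ is arbitrary and $\nu$ is a non-zero reflectionless measure with $\theta_\nu\le1$. We drop the subscript $\nu$ from $\theta$ and $\PP$, and we set $\alpha=1/(s+1)$.

\begin{mlemma}\label{mainlemma}
Let $z\notin\supp\nu$, let $x$ be a point of $\supp\nu$ nearest to $z$, and put $R=|x-z|$, $e=(x-z)/R$. Then
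$$\int_{B(x,R)}\frac{|e\cdot(y-x)|}{|y-x|^{s+1}}\,d\nu(y)\lesssim\PP(x,R)^\alpha,$$
with a constant depending only on $s$ and $d$.
\end{mlemma}

Near $x$, the measure lies essentially on one side of the tangent plane to the empty ball, so there is no cancellation in the component of the Riesz transform along $e$. To use this we need pointwise information on the truncated transforms.

The linear map $\Lambda_\nu$ vanishes on functions of mean zero. Hence $\Lambda_\nu(\psi)=c_\nu\int\psi\,d\nu$ for some $c_\nu\in\R^d$. Set
$$T_t(x)=\int\big(K_t(y-x)-K_1(y)\big)\,d\nu(y)-c_\nu.$$
This function is continuous in $x$. By \eqref{pairing}, for every compactly supported Lipschitz function $\psi$,
\begin{equation}\label{Tid}
\int T_t\,\psi\,d\nu=-\frac12\iint(K-K_t)(y-u)\big(\psi(u)-\psi(y)\big)\,d\nu(y)\,d\nu(u).
\end{equation}

\begin{lemma}\label{lemdoub}
Let $x\in\supp\nu$, $t>0$ and $|e|=1$. Suppose that $B=B(x,3t)$ satisfies $\nu(B)\le D\,\nu(B(x,t))$. Put
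$$\beta=\frac1{t\,\nu(B)}\int_B|e\cdot(y-x)|\,d\nu(y),\qquad J=\int\frac{t\,|e\cdot(y-x)|}{(t+|y-x|)^{s+2}}\,d\nu(y).$$
Then $|e\cdot T_t(x)|\lesssim D\,\big(\beta\,\PP(x,t)+J^\alpha\big)$.
\end{lemma}

\begin{proof}
Take $x=0$. Directly from the definitions,
\begin{equation}\label{bJ}
\beta\le3,\qquad\beta\,\theta(0,3t)\lesssim J\le\PP(0,t)\lesssim1.
\end{equation}
For $|u|\le2t$ we have
$$e\cdot\big(K_t(y-u)-K_t(y)\big)=-(e\cdot u)\,k_t(y-u)+(e\cdot y)\big(k_t(y-u)-k_t(y)\big).$$
So \eqref{kt} gives
\begin{equation}\label{Tosc}
|e\cdot(T_t(u)-T_t(0))|\lesssim\frac{|e\cdot u|}t\,\PP(0,t)+J.
\end{equation}

Choose $\psi$ with $\chi_{B(0,t)}\le\psi\le\chi_{B(0,2t)}$ and $\Lip\psi\le1/t$. The component along $e$ of the right side of \eqref{Tid} has absolute value at most
$$\frac1t\iint_{B\times B}\frac{|e\cdot(y-u)|}{|y-u|^s}\,d\nu(y)\,d\nu(u).$$
Let $\lambda>0$. By \eqref{near}, the pairs with $|y-u|\le\lambda t$ contribute at most $C\lambda\,\nu(B)$. The other pairs contribute at most
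$$\frac{2\,\nu(B)}{t\,(\lambda t)^s}\int_B|e\cdot y|\,d\nu(y)\lesssim\lambda^{-s}J\,\nu(B).$$
Optimizing in $\lambda$ we get the bound $CJ^\alpha\nu(B)$. Together with \eqref{Tosc}, this yields
$$|e\cdot T_t(0)|\int\psi\,d\nu\lesssim\big(\beta\,\PP(0,t)+J+J^\alpha\big)\,\nu(B).$$
Since $J\lesssim J^\alpha$ and $\nu(B)\le D\int\psi\,d\nu$, the lemma follows.
\end{proof}

The boundedness of $T_t$ is the Cotlar type lemma of \cite{JN1}. We need the following refinement.

\begin{lemma}\label{lemcot}
For all $x\in\supp\nu$ and $t>0$ we have $|T_t(x)|\lesssim\PP(x,t)^\alpha$.
\end{lemma}

\begin{proof}
Both sides are continuous in $x$. So we may assume that $\liminf_{r\to0}\nu(B(x,r))/r^d>0$, as this holds $\nu$-a.e. Put $t_i=3^{-i}t$. There is then a least $n\ge0$ such that $\nu(B(x,3t_n))\le3^{d+1}\nu(B(x,t_n))$. By minimality, $\theta(x,t_i)\lesssim3^{-i}\theta(x,t)$ for $0\le i\le n$. It follows that $\PP(x,t_n)\lesssim\PP(x,t)$ and
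$$|T_{t_n}(x)-T_t(x)|\le\int_{B(x,t)}|K_{t_n}(y-x)|\,d\nu(y)\lesssim\sum_{i=0}^n\theta(x,t_i)\lesssim\PP(x,t).$$
Lemma \ref{lemdoub} and \eqref{bJ}, applied at the scale $t_n$ in all directions, give $|T_{t_n}(x)|\lesssim\PP(x,t_n)^\alpha$. As $\PP\lesssim\PP^\alpha$, we are done.
\end{proof}

\begin{proof}[Proof of Main Lemma \ref{mainlemma}]
Take $x=0$, so that $z=-Re$. If $y\in\supp\nu$, then $|y+Re|\ge R$, that is, $e\cdot y\ge-|y|^2/(2R)$. Thus
$$|e\cdot y|\le e\cdot y+\frac{|y|^2}R\qquad\mbox{on }\supp\nu.$$
For $t<R$ we have
$$\int_{B(0,R)}K_t\,d\nu=T_t(0)-T_R(0)+\int_{B(0,R)}K_R\,d\nu,$$
and the last integral has modulus at most $\theta(0,R)$. Splitting at $|y|=\lambda R$ and using \eqref{near}, we also get
$$\frac1R\int_{B(0,R)}|y|^{1-s}\,d\nu(y)\lesssim\inf_{\lambda>0}\big(\lambda+\lambda^{-s}\theta(0,R)\big)\lesssim\PP(0,R)^\alpha.$$
Estimating $T_R(0)$ by Lemma \ref{lemcot}, we arrive at
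\begin{equation}\label{onesided}
\int_{B(0,R)}|e\cdot y|\,k_t(y)\,d\nu(y)\le e\cdot T_t(0)+C\,\PP(0,R)^\alpha.
\end{equation}
As $t\downarrow0$, the left side increases to the integral we want to bound. That integral is finite, because $T_t(0)$ is bounded. It remains to find $t_n\to0$ with $e\cdot T_{t_n}(0)\to0$.

If $\theta(0,t)\to0$ as $t\to0$, then $\PP(0,t)\to0$, and Lemma \ref{lemcot} shows that any sequence will do.

Otherwise there are $c>0$ and $t_n\to0$ with $\theta(0,t_n)\ge c$. Lemma \ref{lemdoub} applies at these scales with $D=3^s/c$. Let $\beta_n$ and $J_n$ be the corresponding quantities. The part of $J_n$ coming from $|y|>R$ is $O(t_n/R)$. The remaining part tends to $0$ by dominated convergence, since $|e\cdot y|\,|y|^{-s-1}$ is integrable on $B(0,R)$. So $J_n\to0$, and $\beta_n\lesssim J_n/c\to0$ by \eqref{bJ}. Hence $e\cdot T_{t_n}(0)\to0$.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}

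\begin{proof}[Proof of Theorem \ref{th1}]
Suppose that there are non-zero reflectionless measures satisfying \eqref{massive}. Among them choose one, $\nu$, supported on an affine subspace $V$ of the least possible dimension $m$. We may assume that $V$ is a linear subspace and that $\theta=\theta_\nu\le1$. Let $c>0$ be the infimum in \eqref{massive}. A unit ball of $V$ is covered by $Cr^{-m}$ balls of radius $r<1$, so the growth condition forces $m\ge s$. As $s\notin\Z$, we have $m>s$.

We will find points $x_n\in\supp\nu$, radii $\rho_n\ge1$ and unit vectors $e_n\in V$ such that the measures $\nu_n=\rho_n^{-s}\nu(x_n+\rho_n\,\cdot\,)$ satisfy
\begin{equation}\label{goal}
\inf_n\inf_{y\in\supp\nu_n}\nu_n(B(y,1))>0,\qquad\int_{1/n<|y|\le n}\frac{|e_n\cdot y|}{|y|^{s+1}}\,d\nu_n(y)\to0.
\end{equation}
This gives a contradiction. Indeed, along a subsequence $e_n\to e$ and $\nu_n$ converges weakly to a measure $\nu_\infty$ with $s$-growth. Since $0\in\supp\nu_n$, this measure is not zero, and it is reflectionless by Lemma \ref{lemcomp}. Each point of its support is a limit of points of $\supp\nu_n$, so it satisfies \eqref{massive}. By the second part of \eqref{goal} it is supported on $V\cap e^\perp$, which has dimension $m-1$.

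We first explain how to choose an empty ball. Let $a\in\supp\nu$ and $r\ge1$. Apply the weak type inequality for the Hardy--Littlewood maximal operator of $V$ to $\nu|_{B(a,2r)}$. It provides a point $z\in V\cap B(a,r)$ such that
$$\nu(B(z,t))\lesssim\nu(B(a,2r))\,(t/r)^m\qquad\mbox{for }0<t\le r.$$
Let $R=\dist(z,\supp\nu)\le r$, and let $x$ be a point of $\supp\nu$ nearest to $z$. For $R\le t\le r$, the ball $B(x,t)$ is contained in both $B(z,2t)$ and $B(a,3r)$. Therefore
\begin{equation}\label{generic}
\theta(x,t)\lesssim\PP(a,r)\,(t/r)^{m-s}\qquad\mbox{for }R\le t\le r,\ t>0.
\end{equation}
If $R>0$, this and $\PP(x,r)\lesssim\PP(a,r)$ give $\PP(x,R)\lesssim\PP(a,r)$. The vector $e=(x-z)/R$ belongs to $V$, and by the Main Lemma
\begin{equation}\label{flat}
\int_{B(x,R)}\frac{|e\cdot(y-x)|}{|y-x|^{s+1}}\,d\nu(y)\lesssim\PP(a,r)^\alpha.
\end{equation}
Now let $c'=\inf\{\theta(a,r):a\in\supp\nu,\ r\ge1\}$.

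\medskip
\noindent\emph{Case 1: $c'=0$.} Take $a_n\in\supp\nu$ and $r_n'\ge1$ with $\theta(a_n,r'_n)\to0$. By \eqref{massive}, $r_n'\to\infty$. For $L\ge1$,
$$\PP(a_n,r_n'/L)\lesssim L^s\,\theta(a_n,r_n')+L^{-1}.$$
Letting $L$ grow slowly with $n$, we find $r_n\ge1$ such that $\PP(a_n,r_n)\to0$. Let $x_n,R_n$ be given by the construction above. By \eqref{generic} with $t=\max(R_n,1)$,
$$c\,\max(R_n,1)^{-s}\lesssim\PP(a_n,r_n).$$
So $R_n\to\infty$, and after passing to a subsequence $R_n\ge n$. Then \eqref{flat} gives \eqref{goal} with $\rho_n=1$.

\medskip
\noindent\emph{Case 2: $c'>0$.} Fix $a\in\supp\nu$. Now \eqref{generic} gives $c'\lesssim(\max(R,1)/r)^{m-s}$. Since $m>s$, we have $R\to\infty$ as $r\to\infty$. So we can choose $x_n,R_n,e_n$ with $R_n\ge n^{2n}$. The integral in \eqref{flat} is bounded by a constant. Hence, for some $0\le i<n$, the annulus $n^{2i}<|y-x_n|\le n^{2i+2}$ contributes at most $C/n$ to it. Then \eqref{goal} holds with $\rho_n=n^{2i+1}$, the infimum being at least $c'$.
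\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
The measure $\mu$ has $s$-growth, and by restricting it to large balls we may assume that it is finite. Suppose that the conclusion fails. After passing to a subsequence, $r_{j+1}\le r_j/2$, and there are $c>0$ and a Borel set $F$ with $\mu(F)>0$ such that
$$\theta_\mu(x,r_j)\ge c\qquad\mbox{for all $x\in F$ and all $j$.}$$
Apply Lemma \ref{lembessel} to the radii $Lr_j$, for $L=1,2,\ldots$ In view of the growth condition, for $\mu$-a.e.\ $x$ we get $r_j^{-s}\OO_\mu(x,Lr_j)\to0$ for all $L$. Fix such an $x\in F$ which is also a $\mu$-density point of $F$.

Along a subsequence, the measures $\mu_j=r_j^{-s}\mu(x+r_j\,\cdot\,)$ converge weakly to a measure $\nu$ with $s$-growth and $\nu(B(0,1))\ge c$. It is reflectionless by \eqref{scale} and Lemma \ref{lemcomp}.

Let $y\in\supp\nu$ and $\ve>0$. Then $\liminf_j\mu_j(B(y,\ve))>0$, while $\mu(B(x,Lr_j)\setminus F)=o(r_j^s)$ for every $L$. So $B(x+r_jy,\ve r_j)$ meets $F$ for large $j$, and then $\mu_j(B(y,1+\ve))\ge c$. Letting $j\to\infty$ and $\ve\to0$ we get $\nu(B(y,1))\ge c$. This contradicts Theorem \ref{th1}.
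\end{proof}

\section{Proof of Theorem \ref{th3}}

In this section $s\notin\Z$, and $E,\sigma,h,A$ are as in the definition of a homogeneous set. Implicit constants depend only on $s$, $d$ and $A$. By a covering argument,
\begin{equation}\label{hdoub}
\sigma(B(x,\lambda r))\lesssim\lambda^d\,h(r)\qquad\mbox{for all $x\in\R^d$, $r>0$, $\lambda\ge1$.}
\end{equation}
For $j\in\Z$ put $\ell_j=2^{-j}$, $h_j=h(\ell_j)$ and $\theta_j=h_j/\ell_j^s$. Then
\begin{equation}\label{thetaij}
\theta_j\lesssim2^{d|i-j|}\theta_i,\qquad\Sigma:=\sum_{j\in\Z}\theta_j^2\approx\int_0^\infty\Big(\frac{h(r)}{r^s}\Big)^2\frac{dr}r.
\end{equation}

\begin{proposition}\label{prop}
Let $\mu$ be any measure supported on $E$ with $\theta_\mu\le1$ and $\|R^s_\mu\|\le1$. Then $\mu(E)\lesssim\Sigma^{-1/2}$.
\end{proposition}

This implies Theorem \ref{th3}. Indeed, by Prat's theorem \cite{Prat2}, which extends results of Tolsa and Volberg, for all $0<s<d$ and all compact sets $E$ the capacity $\gamma_s(E)$ is comparable to its version defined with positive measures, and thus
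$$\gamma_s(E)\approx\sup\{\mu(E):\ \supp\mu\subset E,\ \theta_\mu\le1,\ \|R^s_\mu\|\le1\}.$$
So the proposition gives $\gamma_s(E)\lesssim\Sigma^{-1/2}$. Testing \eqref{wolff} with a small multiple of $\Sigma^{-1/2}\sigma$ gives $\Sigma^{-1/2}\lesssim\Cw(E)$, and \eqref{easy} closes the chain of inequalities.

For the rest of the section we fix
$$a=\frac1{8d},\qquad p=3-a.$$
We start with a finite version of Theorem \ref{th1}.

\begin{lemma}\label{lemfin}
For every $C_*\ge1$ there is $N_0$ with the following property. Let $N\ge N_0$, and let $\mu$ be a measure with $s$-growth (with any constant) such that
\begin{enumerate}
\item $\theta_\mu(y,r)\le C_*$ for $|y|\le N$ and $1/N\le r\le N$;
\item $\mu(B(y,1))\ge1/C_*$ for $y=0$ and for all $y\in B(0,N)\cap\supp\mu$;
\item $\int\theta_\mu(y,2^i)^{p-1}(1+|y|)^{-d-1}\,d\mu(y)\le C_*2^{|i|/2}$ for all $i\in\Z$.
\end{enumerate}
Then $\OO_\mu(0,N)\ge N^{-2}$.
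\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\mu_n$ with $N_n\to\infty$. By (1) and (2), a subsequence converges weakly to a non-zero measure $\nu$ which has $s$-growth and satisfies \eqref{massive}. By \eqref{mono}, $\OO_{\mu_n}(0,L)\le1/(LN_n)\to0$ for each $L$.

Since $\theta\le1+\theta^{p-1}$, conditions (1) and (3) give, for $N_n\ge L\ge1$,
$$\int_{B(0,L)}\theta_{\mu_n}(y,2^i)\,d\mu_n(y)\le C(L,C_*)\,2^{|i|/2}.$$
Multiplying by $2^i$ and summing over $2^i\le2t$, we see that the double integral in \eqref{tight1} is $O(t^{1/2})$, uniformly in $n$. Taking $L=1$ and using (2), we also get $\theta_{\mu_n}(0,r)\le C(C_*)\,r^{1/2}$ for $r\ge1$, which implies \eqref{tight2}. So $\nu$ is reflectionless by Lemma \ref{lemcomp}, contrary to Theorem \ref{th1}.
\end{proof}

We will use dyadic cubes on $E$. By \cite[Theorem 2.1]{KRS}, after repeating and relabelling generations, there are Borel partitions $\DD_j$ of $E$, $j\in\Z$, each one refining the previous one, and an absolute constant $c_0\in(0,1)$, such that every $Q\in\DD_j$ contains a point $z_Q$ with
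$$E\cap B(z_Q,c_0\ell_j)\subset Q,\qquad\diam Q\le\ell_j.$$
Thus $\sigma(Q)\approx h_j$, and only boundedly many cubes of $\DD_j$ lie within distance $\ell_j$ of $Q$.

Let $\mu$ be as in Proposition \ref{prop}, with $\kappa=\mu(E)>0$. Define $f_j=\mu(Q)/\sigma(Q)$ on each $Q\in\DD_j$. This is a martingale with respect to $\sigma$, and
\begin{equation}\label{mart}
\int f_j\,d\sigma=\kappa,\qquad f_{j+1}\lesssim f_j,\qquad\theta_jf_j\lesssim1.
\end{equation}
Set
$$M_j=\int f_j^p\,d\sigma,\qquad w_j=\theta_j^2M_j.$$
By Jensen's inequality, $M_j$ is non-decreasing and $M_j\ge\kappa^p$. Hence the proposition will follow from
\begin{equation}\label{sumw}
\sum_jw_j\lesssim\kappa^{1-a}.
\end{equation}
Each single term satisfies this bound, because $w_j\lesssim\int f_j^{1-a}\,d\sigma\le\kappa^{1-a}$.

The scales at which the martingale moves are controlled by the growth condition alone.

\begin{lemma}\label{lemmove}
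We have $\sum_j\theta_j^2\,(M_{j+1}-M_j)\lesssim\kappa^{1-a}$.
\end{lemma}

\begin{proof}
Let $u=f_{j+1}/f_j$, with $u=1$ where both vanish. By \eqref{mart}, $0\le u\le C$. In this range,
$$u^p-1-p(u-1)\approx(u-1)^2\approx1+(1-a)(u-1)-u^{1-a}.$$
The function $u-1$ has $\sigma$-mean zero on each cube of $\DD_j$, and $\theta_j^2f_j^p\lesssim f_j^{1-a}$. Therefore
$$\theta_j^2(M_{j+1}-M_j)\lesssim\int f_j^{1-a}(u-1)^2\,d\sigma\approx\int f_j^{1-a}\,d\sigma-\int f_{j+1}^{1-a}\,d\sigma.$$
The last two integrals lie in $[0,\kappa^{1-a}]$, and the sum telescopes.
\end{proof}

Let $N$ be a large integer and $\eta\in(0,1)$. In the spirit of the regular cubes of \cite{JN2}, we call $j$ \emph{dominant} if
$$w_i\le2^{|i-j|/N}w_j\qquad\mbox{for all }i\in\Z.$$
We call $j$ \emph{good} if it is dominant and $M_{j+N}\le(1+\eta)M_{j-N}$.

\begin{lemma}\label{lemgood}
There are $N$, $\eta$ and $c>0$, depending only on $s$, $d$ and $A$, such that for every good $j$
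$$\int\bigg(\frac{\OO_\mu(x,2N\ell_j)}{\mu(B(x,14N\ell_j))}\bigg)^2d\mu(x)\ge c\,\kappa^a\,w_j.$$
\end{lemma}

\begin{proof}
Assume that $N\ge8$ and $15N\le c_02^{N-1}$. In this proof constants do not depend on $N$ or $\eta$ unless this is indicated. Write $g=f_{j-N}$ and $M=M_{j-N}$. Since $j$ is good,
\begin{equation}\label{window}
M\le M_i\le2M\quad\mbox{and}\quad\theta_i\le2\theta_j\qquad\mbox{for }|i-j|\le N.
\end{equation}
Let $X$ be the union of the sets $E\cap B(z_Q,c_0\ell_{j-N}/2)$, $Q\in\DD_{j-N}$. As $g$ is constant on these cubes, $\int_Xg^p\,d\sigma\ge4c_1M$ for some $c_1>0$. We now remove three sets from $X$, each carrying at most $c_1M$ of this integral.

The first one is $\{g<c_1^{1/p}\kappa\}$. It carries at most $c_1\kappa^p\le c_1M$.

For the second one, let $u=f_{j+N}/g$ where $g>0$. Since $p\ge2$, we have $u^p-1-p(u-1)\ge(u-1)^2$ for all $u\ge0$. Hence
$$\int g^p(u-1)^2\,d\sigma\le M_{j+N}-M\le\eta M.$$
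We remove the cubes $Q\in\DD_{j-N}$ on which $|u-1|>1/2$ somewhere. As $u$ is constant on the cubes of $\DD_{j+N}$, such a cube satisfies $\int_Q(u-1)^2\,d\sigma\ge c(N)\sigma(Q)$. So these cubes carry at most $c_1M$, provided that $\eta=\eta(N)$ is small enough.

The third set takes care of distant scales. For every $i\in\Z$,
$$\int\theta_\mu(y,\ell_i)^{p-1}\,d\mu(y)\lesssim\ell_i^{-s(p-1)}\sum_{P\in\DD_i}\mu(P)^p\lesssim\theta_i^{p-1}M_i=w_i\,\theta_i^{-a}.$$
By dominance, \eqref{thetaij}, and the inequality $1/N+ad\le1/4$, this is at most $C2^{|i-j|/4}\theta_j^{p-1}M$. Consider
$$H(x)=\frac1{h_j}\sum_{i\in\Z}2^{-|i-j|/2}\int\frac{\theta_\mu(y,\ell_i)^{p-1}}{(1+|y-x|/\ell_j)^{d+1}}\,d\mu(y).$$
By \eqref{hdoub} and Fubini's theorem, $\int H\,d\sigma\lesssim\theta_j^{p-1}M$. So, for a large constant $C_1$, the set $\{H>C_1\theta_j^{p-1}g^p\}$ carries at most $c_1M$. We remove it too.

The remaining set $X'$ satisfies $\int_{X'}g^p\,d\sigma\ge c_1M$. Fix $x\in X'$ and let $Q\in\DD_{j-N}$ contain $x$. Then $E\cap B(x,15N\ell_j)\subset Q$, and
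\begin{equation}\label{compar}
\tfrac12\,g(x)\,\sigma(P)\le\mu(P)\le2\,g(x)\,\sigma(P)
\end{equation}
for all $P\in\DD_{j+N}$ contained in $Q$, and so also for all $P\in\DD_j$ contained in $Q$. From this, \eqref{hdoub} and \eqref{window} we get
\begin{equation}\label{upper}
\mu(B(y,r))\lesssim g(x)\,\theta_j\,r^s\qquad\mbox{if $B(y,r)\subset B(x,15N\ell_j)$ and $r\ge\ell_{j+N}$.}
\end{equation}
Also, $\mu(B(y,\ell_j))\gtrsim g(x)h_j$ for all $y\in Q$, since this ball contains the cube of $\DD_j$ to which $y$ belongs.

It follows that the measure
$$\widetilde\mu=\frac1{g(x)h_j}\,\mu(x+\ell_j\,\cdot\,)$$
satisfies conditions (1) and (2) of Lemma \ref{lemfin}. Condition (3) follows by rescaling the inequality $H(x)\le C_1\theta_j^{p-1}g(x)^p$. The constant $C_*$ does not depend on $N$. We now fix $N\ge N_0(C_*)$, and then $\eta$. By Lemma \ref{lemfin} and \eqref{scale},
$$\OO_\mu(x,N\ell_j)\ge N^{-2}g(x)^2\,h_j\,\theta_j.$$

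Let $P\in\DD_j$ contain $x$. By \eqref{mono} and \eqref{upper}, for every $x'\in P$,
$$\frac{\OO_\mu(x',2N\ell_j)}{\mu(B(x',14N\ell_j))}\ge c(N)\,g(x)\,\theta_j.$$
We square, integrate over the cubes $P\in\DD_j$ which meet $X'$, and use \eqref{compar}. The integral in the statement is then at least
$$c(N)\,\theta_j^2\int_{X'}g^3\,d\sigma\ge c(N)\,\kappa^a\theta_j^2\int_{X'}g^p\,d\sigma\ge c(N)\,\kappa^aw_j.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Fix $N$ and $\eta$ as in Lemma \ref{lemgood}. The sequence $(w_j)$ is positive and bounded. So, for each $i$, the quantity $2^{-|i-j|/N}w_j$ attains its maximum at some $j$. This $j$ is dominant by the triangle inequality, and $w_i\le2^{-|i-j|/N}w_j$. Consequently
$$\sum_iw_i\lesssim\sum_{j\ \mathrm{dominant}}w_j.$$
If $j$ is dominant but not good, then by \eqref{thetaij}
$$w_j\le\Big(1+\frac1\eta\Big)\theta_j^2\,(M_{j+N}-M_{j-N})\lesssim\sum_{|i-j|\le N}\theta_i^2\,(M_{i+1}-M_i).$$
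By Lemma \ref{lemmove}, these indices contribute at most $C\kappa^{1-a}$. By Lemmas \ref{lemgood} and \ref{lembessel}, the good indices contribute at most $C\kappa^{-a}\kappa$. This proves \eqref{sumw}. Thus $\kappa^{3-a}\Sigma\lesssim\kappa^{1-a}$, as required.
\end{proof}

\section{Reflectionless measures for other Calder\'on--Zygmund kernels}\label{secother}

Consider now the kernels
\begin{equation}\label{genker}
K(x)=x\,k(x),
\end{equation}
where $k\in C^\infty(\R^d\setminus\{0\})$ is even, strictly positive and homogeneous of degree $-s-1$. After multiplying by a constant we may assume that $k(x)\le|x|^{-s-1}$. Then $k_t=\min(k,t^{-s-1})$ satisfies \eqref{kt} and coincides with $k$ for $|x|\ge t$. No other property of the Riesz kernel was used in the proofs of Theorem \ref{th1}, of Theorem \ref{th2} for measures with $s$-growth, or of Proposition \ref{prop}. So these results hold for all the kernels \eqref{genker}.

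In this generality the hypothesis \eqref{massive} cannot be omitted, not even in the range of \cite{PT}.

\begin{theorem}
For every $0<s<1$ there are a kernel of the form \eqref{genker} in $\R^3$ and a non-zero measure $\nu$ which is reflectionless for it, and such that the associated operator is bounded in $L^2(\nu)$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the symmetry group of the cube $[-1,1]^3$, and let $\mathcal V$ be the set of the eight unit vectors pointing to its vertices. Define $\nu$ by
$$\int f\,d\nu=\sum_{v\in\mathcal V}\int_0^\infty f(tv)\,t^{s-1}\,dt.$$
This measure has $s$-growth. Since $s<1$, on $\supp\nu\setminus\{0\}$ we have
$$\int|y-x|^{-s}|y|^{-s/2}\,d\nu(y)=C|x|^{-s/2}$$
with $C<\infty$. By Schur's test, even the kernel $|y-x|^{-s}$ defines a bounded operator in $L^2(\nu)$.

Let $k$ be smooth, $\Gamma$-invariant and homogeneous of degree $-s-1$. It is even, as is $\nu$, so the limit
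$$F(x)=\lim_{L\to\infty}\int_{B(0,L)}(y-x)\,k(y-x)\,d\nu(y)$$
exists for $x\in\supp\nu\setminus\{0\}$. When $k>0$, \eqref{pairing} reduces to $\Lambda_\nu(\psi)=\int F\psi\,d\nu$. The function $F$ is homogeneous of degree $0$ and commutes with $\Gamma$, which contains a rotation of order three about each diagonal. Hence $F(x)=\phi(k)\,x/|x|$, where the real number $\phi(k)$ is linear in $k$. It is enough to find two such functions $k_\pm\ge0$ with $\phi(k_+)>0>\phi(k_-)$. Adding a non-negative multiple of one of them to $|x|^{-s-1}$ then gives $k>0$ with $\phi(k)=0$.

Take adjacent $u,v\in\mathcal V$, so that $u\cdot v=1/3$. The four diagonals span six planes, each containing exactly two of them. For all but finitely many $t_0>0$, the vector $w=t_0v-u$ lies in only one of these planes. Fix such a $t_0$. In particular, no vector of the orbit $\Gamma w$ is parallel to a diagonal.

Suppose that $tv'-u$ is parallel to $\gamma w=t_0\gamma v-\gamma u$, with $t>0$, $v'\in\mathcal V$ and $\gamma\in\Gamma$. Then $v'\ne\pm u$, and $\gamma u,\gamma v$ are adjacent vectors among $\pm u,\pm v'$. Comparing coefficients, we find that $v'$ is adjacent to $u$ and that $t=t_0$ or $t=1/t_0$.

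Now let $k\ge0$ be as above, with $k(w)>0$, and supported in a narrow conical neighborhood of $\Gamma w$. By compactness, only the three rays adjacent to $u$ contribute to $F(u)$, and only for $t$ near $t_0$ or $1/t_0$. Thus
$$\phi(k)=u\cdot F(u)=3\int_0^\infty\Big(\frac t3-1\Big)\,k(tv-u)\,t^{s-1}\,dt.$$
An element of $\Gamma$ interchanges $u$ and $v$, so $k(t^{-1}v-u)=t^{s+1}k(tv-u)$. Substituting $1/t$ for $t$ and averaging the two expressions, we obtain
$$\phi(k)=\frac32\int_0^\infty b(t)\,k(tv-u)\,dt,\qquad b(t)=\frac{t^s+t^{-1}}3-t^{s-1}-1.$$
Since $b(1/t)=t^{1-s}b(t)$, the number $\phi(k)$ has the sign of $b(t_0)$, provided that $b(t_0)\neq0$ and the neighborhood is narrow enough. Finally, $b(1)=-4/3$ and $b(t)\to+\infty$ as $t\to\infty$, so both signs occur.
\end{proof}

In this example $\nu(B(x,1))\approx|x|^{s-1}$ for large $x\in\supp\nu$. Any proof that the Riesz transform has no non-zero reflectionless measure which fades away at infinity must therefore use more than the size, smoothness, homogeneity and direction of its kernel.

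\end{document}
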